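\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{ques}{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tw}{tw}

\title{Trace fields and Salem stretch factors in mapping class groups of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the trace fields of pseudo-Anosov maps with orientable foliations on the closed surface of genus $g$ are exactly the real number fields of degree at most $g$. We also prove that a Salem number has a power which is the stretch factor of such a map if and only if its degree is at most $2g$, and that a positive proportion of the Salem numbers of each such degree need no power. Both results come from a family of pseudo-Anosov maps whose homological characteristic polynomials depend linearly on Dehn twist exponents.
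\end{abstract}

\maketitle

\section{Introduction}

Let $\Mod(S_g)$ be the mapping class group of the closed oriented surface $S_g$ of genus $g\geq 2$. A pseudo-Anosov class $f\in\Mod(S_g)$ has a \emph{stretch factor} $\lambda(f)>1$ and a \emph{trace field}
\[
\Q\big(\lambda(f)+\lambda(f)^{-1}\big)\subset\R .
\]
The latter is also the trace field of the Veech group of the flat surface on which $f$ acts \cite{KS,McM}. We call $f$ \emph{orientable} if its invariant foliations are orientable. The orientable classes are those represented by hyperbolic affine automorphisms of translation surfaces.

\begin{ques}
For a fixed genus $g$, which stretch factors and which trace fields occur on $S_g$?
\end{ques}

The \emph{degrees} that occur are known. Thurston \cite{Th} bounded the degree of $\lambda(f)$ by $6g-6$. Shin \cite{Sh} constructed, for each $g$, an orientable class on $S_g$ whose stretch factor is a Salem number of degree $2g$, and conjectured that all even degrees up to $6g-6$ occur. Strenner \cite{St} proved this, and determined all the possible degrees of stretch factors and of trace fields. Lanneau and Liechti \cite{LL} realized each trace field degree $d\leq g$ in every component of every stratum of Abelian differentials.

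It is harder to prescribe the number or the field itself. Fried \cite{Fr} asked whether every bi-Perron unit has a power that is a stretch factor; see also \cite[Section 10]{Mar}. Pankau \cite{Pa} proved this for Salem numbers, and showed that every totally real field is a trace field. Further realization results are in \cite{LP}, \cite{Ke} and \cite[Section 6.5]{RZ}. These constructions do not aim at the least possible genus, and in the least genus there is a real restriction: by Baik, Rafiqi and Wu \cite{BRW}, for $g\geq 10$ almost all bi-Perron units of degree at most $2g$ fail to be stretch factors on $S_g$. In genus two, every real quadratic field is the trace field of an orientable class \cite{Ca,McM}.

\subsection*{Main Theorems}
We classify the trace fields of orientable classes in every genus.

\begin{thm}\label{thm:A}
Let $g\geq2$. A field $K\subset\R$ is the trace field of an orientable pseudo-Anosov class in $\Mod(S_g)$ if and only if $[K:\Q]\leq g$.
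\end{thm}

Thus the signature, the discriminant and the Galois group of $K$ impose no condition. For example, $\Q(\sqrt[g]{2}\,)$ is the trace field of a translation surface of genus $g$.

Recall that a \emph{Salem number} is an algebraic unit $\lambda>1$ of degree $2d\geq4$ whose conjugates are $\lambda^{\pm1}$ and $2d-2$ points of the unit circle. For these numbers we solve Fried's problem, for orientable classes, in each genus separately.

\begin{thm}\label{thm:B}
Let $g\geq 2$. A Salem number has a power that is the stretch factor of an orientable pseudo-Anosov class in $\Mod(S_g)$ if and only if its degree is at most $2g$.

Moreover, let $2\leq d\leq g$. Among the Salem numbers of degree $2d$, ordered by size, those that are themselves such stretch factors have positive lower density.
\end{thm}

Both theorems follow from a realization theorem for polynomials, which involves no powers and no congruence conditions.

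\begin{thm}\label{thm:C}
For each $d\geq2$ there is an open convex subset $\Omega_d$ of the space of monic real polynomials of degree $d-1$ with the following properties.
\begin{enumerate}
\item Some member of $\Omega_d$ has $d-1$ distinct roots in $(-2,2)$. For each $r$ with $0\leq r\leq d-1$ and $r\equiv d-1 \pmod 2$, some member has only simple roots, exactly $r$ of which are real.
\item Let $g\geq d$ and let $B\subset\Omega_d$ be compact. There is $R$ such that, whenever
\[
F(z)=(z-\tau)\,Q(z)\in\Z[z],\qquad \tau\geq R,\quad Q\in B,
\]
there is an orientable pseudo-Anosov class $f\in\Mod(S_g)$ with
\[
\lambda(f)+\lambda(f)^{-1}=\tau
\]
whose characteristic polynomial on $H_1(S_g;\Z)$ is
\[
(s-1)^{2(g-d)}\,s^d\,F(s+s^{-1}).
\]
\end{enumerate}
\end{thm}

Our maps have the form $Th$, where $h$ is fixed and $T$ is a product of powers of Dehn twists about a pants decomposition $\CC$. The main point is to arrange that the intersection matrix of $\CC$ with $h(\CC)$ has rank one. The characteristic polynomial is then an affine function of the twist exponents, so we can solve for the exponents over $\Z$.

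Some ingredients have familiar sources. The map $h$ shifts handles, somewhat as in Penner's examples \cite{Pe2}. Our proof of orientability is a positivity argument in the style of \cite{Pe1}, using paths modeled on the standard train tracks of \cite{PH}. The use of large twists to exclude periodic curves goes back at least to Fathi \cite{Fa}.

\subsection*{Obstructions}
If $f\in\Mod(S_g)$ is orientable, then $\lambda(f)$ or $-\lambda(f)$ is a root of the characteristic polynomial of $f$ on homology, which is reciprocal of degree $2g$. Hence $\lambda(f)$ has degree at most $2g$ and the trace field has degree at most $g$. A Salem number and its powers have the same degree. This proves the ``only if'' parts of Theorems \ref{thm:A} and \ref{thm:B}.

The two classical constructions face further obstructions. Thurston's gives only totally real trace fields \cite{HL}, and Penner's never gives a Salem number \cite{SS}.

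If the foliations need not be orientable, the bound on the degree of the trace field is $3g-3$. Our method does not reach the degrees above $g$.

\begin{ques}
Is every real number field of degree at most $3g-3$ a trace field on $S_g$?
\end{ques}

\subsection*{Outline}
Section \ref{sec:background} collects standard facts. In Section \ref{sec:shift} we attach a family of pseudo-Anosov classes to a labeled graph of a certain kind and compute their characteristic polynomials. Section \ref{sec:examples} describes the graphs that we use, and Section \ref{sec:proofs} deduces the main theorems. One algebraic lemma is postponed to Section \ref{sec:generation}.

\section{Background}\label{sec:background}

\subsection*{Curves and stretch factors}
A \emph{curve} is an isotopy class of essential simple closed curves. We write $i(a,b)$ and $\langle a,b\rangle$ for the geometric and algebraic intersection numbers, and say that $a$ \emph{crosses} $b$ if $i(a,b)>0$. The handedness of the Dehn twist $T_\gamma$ is chosen so that it acts on homology by $a\mapsto a+\langle\gamma,a\rangle\gamma$.

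By the Nielsen--Thurston classification, a mapping class with no periodic curve is pseudo-Anosov. If $f$ is pseudo-Anosov, then for all curves $a$ and $b$,
\begin{equation}\label{eq:growth}
\lim_{k\to\infty} i(f^k(a),b)^{1/k}=\lambda(f)
\end{equation}
\cite[Expos\'e 12]{FLP}. The spectral radius $\lambda_H(f)$ of the action on $H_1(S_g;\R)$ is at most $\lambda(f)$, with equality if and only if $f$ is orientable \cite{BB,LT}.

We use two elementary facts about pants. Any isomorphism between the dual graphs of two pants decompositions of $S_g$ is induced by an orientation-preserving homeomorphism. Any two simple arcs joining the same two distinct boundary circles of a pair of pants are homotopic, if the endpoints may slide along the boundary.

\subsection*{Twisting numbers}
A curve $a$ that crosses $\gamma$ has $i(a,\gamma)$ lifts joining the two boundary circles of the compactified annular cover for $\gamma$. If $a$ and $b$ both cross $\gamma$, choose one such lift of each and orient them toward the same boundary circle. Let $\tw_\gamma(a,b)$ be their algebraic intersection number. It is well defined up to an error bounded by a universal constant, which we write as $O(1)$. With a suitable sign convention, it has the following properties.
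\begin{itemize}
\item[(T1)] We have $\tw_\gamma(a,c)=\tw_\gamma(a,b)+\tw_\gamma(b,c)+O(1)$, and for every mapping class $\phi$ we have $\tw_{\phi\gamma}(\phi a,\phi b)=\tw_\gamma(a,b)+O(1)$.
\item[(T2)] Let $T$ be a product of powers of twists about the curves of a pants decomposition, in which $T_\gamma$ has exponent $k$. Then $\tw_\gamma(Ta,a)=k+O(1)$.
\item[(T3)] There is a constant $c_\gamma$ such that $i(a,b)\geq\big(|\tw_\gamma(a,b)|-c_\gamma\big)\,i(\gamma,b)$.
\end{itemize}

For (T1), and for (T2) when $T=T_\gamma^k$, see \cite[Section 2.4]{MM}. The product of the other twists in $T$ fixes a curve that crosses $\gamma$, so by (T1) it contributes $O(1)$.

For (T3), use geodesics in a fixed hyperbolic metric. A chosen lift of $a$ meets each of the $i(\gamma,b)$ lifts of $b$ at least $|\tw_\gamma(a,b)|-O(1)$ times. Outside a fixed embedded collar of $\gamma$ these lifts wind only a bounded amount. So for each lift of $b$, all but boundedly many of the intersection points lie in the collar, and these project to distinct points of $a\cap b$.

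\section{Construction by shift graphs}\label{sec:shift}

Throughout, $d\geq2$ and $n=d-1$. We write $\Z[t]_n$ for the group of integer polynomials of degree at most $n$. A \emph{cycle} in a graph is an embedded circle.

A \emph{shift graph of degree $d$} is a finite connected directed trivalent graph $\Gamma$ without loops, with a nonzero label $p_e\in\Z[t]_n$ on each edge $e$, subject to three conditions.
\begin{itemize}
\item[(S1)] The labels generate $\Z[t]_n$. At each vertex, the sum of the incoming labels equals the sum of the outgoing labels.
\item[(S2)] There is a directed cycle $C$ such that the constant term of $p_e$ is $1$ on $C$ and $0$ elsewhere. There is a cycle $C'$, not necessarily directed, such that the coefficient of $t^n$ is $\pm1$ on $C'$ and $0$ elsewhere.
\item[(S3)] There is an isomorphism $\sigma\colon\Gamma\setminus C'\to\Gamma\setminus C$ that preserves directions and satisfies $p_{\sigma e}=t\,p_e$.
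\end{itemize}
Here $\Gamma\setminus C$ is obtained by removing the edges and vertices of $C$, so it has one open end for each vertex of $C$. Thus $\sigma$ also matches the vertices of $C'$ with those of $C$.

Since $\sigma$ raises degrees, every edge lies on a unique \emph{chain}
\[
e_0,\quad e_1=\sigma e_0,\quad\dots,\quad e_{\ell-1}=\sigma e_{\ell-2},
\qquad\text{with } e_0\in C,\ e_{\ell-1}\in C' .
\]
The leading coefficient $\eps_e$ of $p_e$ is constant along a chain, so $\eps_e=\pm1$. Define $Q_e\in\Z[z]_n$ by
\[
Q_e(t+t^{-1})=\eps_e\,p_e(t)\,p_e(t^{-1}).
\]

\begin{theorem}\label{thm:shift}
Let $\Gamma$ be a shift graph of degree $d$ with first Betti number $g$. There are a constant $N$, a polynomial $E\in\Z[s]$ and a monic polynomial $P\in\Z[z]$ of degree $d$ with the following property. For every family $x=(x_e)$ of integers $x_e\geq N$, there is an orientable pseudo-Anosov class $f_x\in\Mod(S_g)$ whose characteristic polynomial on homology is
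\[
E(s)\,s^d\Big(P(z)-\sum_e x_eQ_e(z)\Big),\qquad z=s+s^{-1}.
\]
\end{theorem}

The proof occupies this section.

\subsection{The mapping classes}
Choose a pants decomposition $\CC=\{\gamma_e\}$ of $S_g$ with dual graph $\Gamma$. Orient $\gamma_e$ so that a path $a$ passing through it in the direction of $e$ has $\langle\gamma_e,a\rangle=1$.

Cut $S_g$ along the curves $\gamma_e$ with $e\notin C$. The pants at the vertices of $C$ form a torus with $m$ holes, where $m\geq2$ is the length of $C$. Draw it in $\R^2/\Z^2$, with the usual orientation, so that the curves $\gamma_e$ with $e\in C$ are horizontal circles and $C$ runs north. These circles are then oriented east. They cut the torus into $m$ \emph{rows}, with one hole in each row.

A hole may be placed anywhere in its row. So we can add $m$ vertical circles that cut the torus into $m$ \emph{columns}, with one hole in each column and with the holes in any prescribed cyclic order. We choose this order as follows. By (S1), the coefficients of $t^n$ give an orientation of $C'$, with which an edge $e\in C'$ agrees exactly when $\eps_e=1$. The vertices of $C'$ correspond to the holes by (S3). We require that, going west, one meets the holes in the order in which one meets the vertices along $C'$.

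The vertical circles and the curves $\gamma_e$ with $e\notin C$ form a second pants decomposition of $S_g$. There is an isomorphism from $\Gamma$ to its dual graph that is $\sigma$ on $\Gamma\setminus C'$ and carries $C'$ to the westward cycle of columns. Let $h$ be an orientation-preserving homeomorphism that induces this isomorphism. As oriented curves,
\begin{equation}\label{eq:h}
\begin{aligned}
&h(\gamma_e)=\gamma_{\sigma e} &&\text{if } e\notin C',\\
&h(\eps_e\gamma_e)\text{ is a vertical circle oriented north} &&\text{if } e\in C'.
\end{aligned}
\end{equation}
We define
\[
f=f_x=T^x h,\qquad\text{where}\quad T^x=\prod_e T_{\gamma_e}^{\,\eps_e x_e}.
\]

\subsection{The pseudo-Anosov property}

\begin{lemma}\label{lem:pA}
If all $x_e$ are large, then $f$ is pseudo-Anosov.
\end{lemma}

\begin{proof}
Let $e_0,\dots,e_{\ell-1}$ be a chain and put $\gamma=\gamma_{e_{\ell-1}}$. The map $T^x$ fixes every curve of $\CC$. Hence
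\[
f^j(\gamma_{e_0})=h^j(\gamma_{e_0})=\gamma_{e_j}\quad(0\leq j<\ell),
\qquad f^{-\ell}(\gamma)=h^{-\ell}(\gamma).
\]
The vertical circle $h(\gamma)$ crosses the horizontal circle $\gamma_{e_0}$. It follows that $f^{j+1}(\gamma)$ and $h^{j+1}(\gamma)$ both cross $\gamma_{e_j}$. Induction on $j$, using (T1) and (T2), gives
\[
\tw_{\gamma_{e_j}}\big(f^{j+1}(\gamma),h^{j+1}(\gamma)\big)
=\eps_{e_0}(x_{e_0}+\dots+x_{e_j})+O(j+1).
\]
Take $j=\ell-1$. The number $\tw_\gamma(h^\ell\gamma,h^{-\ell}\gamma)$ does not depend on $x$, so $|\tw_\gamma(f^\ell\gamma,f^{-\ell}\gamma)|$ is as large as we like when all $x_e$ are large. By (T1) and (T3), we then have
\begin{equation}\label{eq:convex}
i(f^{\ell}\gamma,\beta)+i(f^{-\ell}\gamma,\beta)\geq 3\,i(\gamma,\beta)
\qquad\text{for every curve }\beta.
\end{equation}

Suppose that $\beta$ is periodic under $f$. The sequence $u_k=i(f^k\gamma,\beta)$ is periodic and nonnegative. Applying \eqref{eq:convex} to $f^{-k}\beta$ gives $u_{k+\ell}+u_{k-\ell}\geq3u_k$, and summing over a period shows that every $u_k$ is zero.

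This holds for every chain, so $\beta$ is disjoint from all the $f$-iterates of all the curves of $\CC$. In particular $\beta\in\CC$. But a curve of $\CC$ on a chain of length $\ell$ crosses its image under $f^\ell$. This contradiction shows that $f$ has no periodic curve.
\end{proof}

\subsection{Orientability}
For each vertex of $\Gamma$, each incoming edge $e$ and each outgoing edge $e'$, choose a simple arc from $\gamma_e$ to $\gamma_{e'}$ in the pants at that vertex. We call these arcs \emph{connectors}. If the vertex lies on $C'$, then $h$ maps its pants to a column. In that case we choose the connectors so that their images lie in the square of the grid that contains the hole of this column, and miss the horizontal circles.

A \emph{positive loop} is a closed path of the following kind. It begins with a connector. Each connector, ending on some $\gamma_e$, is followed by a possibly constant path along $\gamma_e$ in the direction of $\eps_e\gamma_e$, and then by a connector in the pants at the head of $e$. After a small homotopy, a positive loop $a$ passes through each $\gamma_e$ only in the direction of $e$. So if $a$ is homotopic to a simple closed curve, then
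\begin{equation}\label{eq:coherent}
i(\gamma_e,a)=\langle\gamma_e,a\rangle\qquad\text{for all }e.
\end{equation}

\begin{lemma}\label{lem:positive}
Suppose that all $x_e$ are large. If $a$ is a positive loop, or if $a=\eps_e\gamma_e$ with $e\in C'$, then $f(a)$ is homotopic to a positive loop.
\end{lemma}

\begin{proof}
By \eqref{eq:h}, the loop $h(a)$ is made of images of connectors, northward paths in vertical circles, and paths in the curves $\gamma_e$ with $e\notin C$ in the direction of $\eps_e\gamma_e$. It passes through the horizontal circles only northward. It passes through each $\gamma_e$ with $e\notin C$ only in the direction of $e$, because $\sigma$ preserves directions.

Consider one passage of $h(a)$ through a pair of pants of $\CC$. If the vertex of this pair of pants is not on $C$, the passage is the image of a connector. Otherwise the pair of pants is a row. The only images of connectors in this row lie in the square containing its hole. If the loop reaches a vertical circle along one of them, the next connector that it uses lies in the column on the other side of that circle. The hole of that column is in a different row, so the loop first leaves the present row through the top. The passage is therefore of one of four types:
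\begin{itemize}
\item from the bottom to the top along one vertical circle;
\item from the bottom along one vertical circle, across the square with the hole, and along the next vertical circle to the top;
\item from the bottom along a vertical circle, and then into the hole;
\item from the hole to a vertical circle, and then along it to the top.
\end{itemize}

In all cases the passage is a simple arc from an incoming boundary circle to an outgoing one. It belongs to a finite list of arcs that does not depend on $a$ or $x$. Each arc on the list is homotopic, relative to its endpoints, to a connector extended at both ends by paths in the boundary. Fix such a homotopy for each arc.

Thus $h(a)$ is homotopic to a loop that satisfies the definition of a positive loop with one exception: the path along $\gamma_e$ between two consecutive connectors may run against $\eps_e\gamma_e$. However, it does so for fewer than $N_0$ turns, where $N_0$ does not depend on $a$ or $x$. Applying $T^x$ adds $x_e$ turns in the direction of $\eps_e\gamma_e$ to each of these paths. If all $x_e\geq N_0$, the result is homotopic to a positive loop.
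\end{proof}

Let all $x_e$ be large enough for both lemmas, and take $\gamma=\eps_e\gamma_e$ with $e\in C'$. By Lemma \ref{lem:positive} and \eqref{eq:coherent},
\[
i(\gamma,f^k\gamma)=|\langle\gamma,f^k\gamma\rangle|\qquad\text{for all }k\geq1.
\]
Now \eqref{eq:growth} gives $\lambda(f)\leq\lambda_H(f)$. Hence $f$ is orientable.

\subsection{The characteristic polynomial}\label{sec:charpoly}
We use the same letters for curves and maps as for their classes and actions in $H=H_1(S_g;\Z)$.

The classes $\gamma_e$ generate a Lagrangian subgroup $L\subset H$ of rank $g$. The relations among them are generated by those coming from the pants. By (S1), the labels therefore define a surjection $\pi\colon L\to\Z[t]_n$. Let $L_0$ be its kernel.

Modulo the classes $\gamma_e$ with $e\notin C'$, the group $L$ is generated by a single $\gamma_{e'}$ with $e'\in C'$. So every $a\in L$ with $\deg\pi(a)<n$, and also every $a\in L_0$, is a combination of the $\gamma_e$ with $e\notin C'$. For such $a$, \eqref{eq:h} gives
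\begin{equation}\label{eq:label}
ha\in L\qquad\text{and}\qquad \pi(ha)=t\,\pi(a).
\end{equation}
In particular $h$ preserves $L_0$.

The map $T^x$ acts trivially on $L_0$ and on $H/L_0^\perp$. So the product $E(s)$ of the characteristic polynomials of $f$ on these two groups does not depend on $x$. It remains to compute the characteristic polynomial on the symplectic lattice $H_0=L_0^\perp/L_0$, which has rank $2d$. From now on we work in $H_0$.

Let $y\in L/L_0$ be the class with label $1$. By \eqref{eq:label}, $h^jy$ lies in $L/L_0$ and has label $t^j$ for $0\leq j\leq n$. Thus
\[
\gamma_e=p_e(h)\,y\qquad\text{for every }e.
\]
Put $\mu_l=\langle y,h^ly\rangle$. Since $L$ is isotropic, $\mu_l=0$ for $|l|\leq n$. For $e\in C$ and $e'\in C'$ it follows that $\langle\gamma_e,h\gamma_{e'}\rangle=\eps_{e'}\mu_d$. By \eqref{eq:h} this intersection number is $\eps_{e'}$, so $\mu_d=1$.

Let $\chi(s)$ be the characteristic polynomial of $h$ on $H_0$. It is reciprocal of degree $2d$, so $\chi(s)=s^dP(s+s^{-1})$ with $P\in\Z[z]$ monic of degree $d$. For large $|s|$ set
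\[
M(s)=\sum_{l\geq d}\mu_l\,s^{-l}=s^{d}\,\big\langle y,\,h^{-n}(s-h)^{-1}y\big\rangle .
\]
The second expression shows that $\chi M$ is a polynomial divisible by $s^d$. The first shows that $\chi M$ has leading term $s^d$. Hence
\[
\chi(s)M(s)=s^d.
\]

Next, for $0\leq i,j\leq n$,
\[
\big\langle h^iy,\,h(s-h)^{-1}h^jy\big\rangle
=\sum_{k\geq1}\mu_{k+j-i}\,s^{-k}=s^{\,j-i}M(s).
\]
Indeed, the index $k+j-i$ runs over all integers from $1+j-i$ on, and $-n<1+j-i\leq d$. Therefore
\[
G_{ee'}(s):=\big\langle\gamma_e,\,h(s-h)^{-1}\gamma_{e'}\big\rangle
=M(s)\,p_e(s^{-1})\,p_{e'}(s),
\]
so the matrix $G$ has rank one.

We have $fa=ha+\sum_e\eps_ex_e\langle\gamma_e,ha\rangle\gamma_e$. Let $D$ be the diagonal matrix with entries $\eps_ex_e$. By the identity $\det(I-UV)=\det(I-VU)$,
\begin{align*}
\det(s-f)&=\chi(s)\det\big(I-DG(s)\big)\\
&=\chi(s)\Big(1-M(s)\sum_e\eps_ex_e\,p_e(s^{-1})p_e(s)\Big)\\
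&=s^d\Big(P(z)-\sum_ex_eQ_e(z)\Big).
\end{align*}
This completes the proof of Theorem \ref{thm:shift}.

\section{Examples of shift graphs}\label{sec:examples}

\subsection{Graphs with first Betti number $d$}\label{sec:basic}
We define a shift graph $\Gamma_d$ of degree $d=n+1$ for each $n\geq1$.

Suppose first that $n\neq2$. Let $w$ be a word in which each of the letters $1,\dots,n-1$ occurs twice. For $n=1$ the word is empty. For $n\geq 3$, call a letter $j\geq3$ \emph{low} if $j<n/2$ and \emph{high} otherwise, and take
\[
w=\Big(\prod_{j\text{ low}}j\,j\Big)\;2\;1\;2\;\Big(\prod_{k\text{ high}}k\,k\Big)\;1 .
\]
Take a directed path with $2n-1$ edges, and mark its interior vertices in order by the letters of $w$. Give an edge of the path the label
\[
p_J=1-t^n+\sum_{j\in J}t^j,
\]
where $J$ is the set of letters that have occurred exactly once before that edge. Then add the following edges:
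\begin{itemize}
\item an edge labeled $1$ from the end of the path to its start;
\item an edge labeled $t^n$ from the start of the path to its end;
\item for $1\leq j\leq n-1$, an edge labeled $t^j$ from the second vertex marked $j$ to the first.
\end{itemize}
Condition (S1) is immediate. The cycle $C$ consists of the path and the edge labeled $1$, and $C'$ consists of the path and the edge labeled $t^n$. So $\Gamma_d\setminus C'$ is the disjoint union of the open edges labeled $1,\dots,t^{n-1}$, and $\Gamma_d\setminus C$ is the disjoint union of those labeled $t,\dots,t^n$. This gives (S2) and (S3).

For $n=2$, let $\Gamma_3$ be the complete graph on $v_1,\dots,v_4$ with the following directions and labels.
\[
\begin{array}{c|cccccc}
\text{edge} & v_4\to v_1 & v_1\to v_2 & v_2\to v_4 & v_1\to v_3 & v_2\to v_3 & v_3\to v_4\\ \hline
\text{label} & 1 & t & t^2 & 1-t & t-t^2 & 1-t^2
\end{array}
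\]
Here $C$ is the triangle $v_1v_3v_4$ and $C'$ is the triangle $v_2v_3v_4$. The map $\sigma$ carries the open tripod at $v_1$ to the open tripod at $v_2$.

Each $\Gamma_d$ has $2n$ vertices, hence first Betti number $d$, and it has edges labeled $1,t,\dots,t^n$ and $1-t^n$. The following lemma is proved in Section \ref{sec:generation}.

\begin{lemma}\label{lem:generate}
The polynomials $Q_e$ of $\Gamma_d$ generate the group $\Z[z]_n$.
\end{lemma}

\subsection{Adding handles}\label{sec:handles}
Let $q=1+t+\dots+t^{n-1}$, so that $q-tq=1-t^n$. Take an edge labeled $1-t^n$ and remove a segment from its interior. The two remaining pieces keep their label and direction. Join the two new vertices by a forward edge $u$ labeled $q$ and a backward edge $u'$ labeled $tq$.

The result is again a shift graph of degree $d$: the cycle $C$ now passes through $u$, the cycle $C'$ passes through $u'$, and we set $\sigma u=u'$. The first Betti number has increased by one. For $g\geq d$, let $\Gamma_{d,g}$ be obtained from $\Gamma_d$ by doing this $g-d$ times. Every label of $\Gamma_d$ is still a label of $\Gamma_{d,g}$.

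For this graph the polynomial $E$ in Theorem \ref{thm:shift} is
\begin{equation}\label{eq:E}
E(s)=(s-1)^{2(g-d)} .
\end{equation}
To see this, let $y_j$ be the class of the curve belonging to the original edge labeled $t^j$. The group $L_0$ is generated by the classes $\kappa=\gamma_u-(y_0+\dots+y_{n-1})$, one for each added pair $u,u'$. The relations from the pants give $\gamma_u-\gamma_{u'}=y_0-y_n$. Therefore
\[
h\kappa=\gamma_{u'}-(y_1+\dots+y_n)=\kappa .
\]
So $h$ acts trivially on $L_0$, and hence on the dual group $H/L_0^\perp$.

\section{Salem numbers and trace fields}\label{sec:proofs}

For $j\geq1$, let $z_j\in\Z[z]$ be the monic polynomial with $z_j(t+t^{-1})=t^j+t^{-j}$. An edge labeled $1$ has $Q_e=1$, and an edge labeled $1-t^n$ has $Q_e=z_n-2$.

Let $\mathcal K$ be the cone of nonnegative real combinations of the polynomials $Q_e$ of $\Gamma_d$. By Lemma \ref{lem:generate}, it has nonempty interior in the space of real polynomials of degree at most $n$. We define $\Omega_d$ to be the set of monic polynomials of degree $n$ in this interior. For example,
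\[
\Omega_2=\{z-a: a<2\},\qquad \Omega_3=\{z^2-4+b(z-2)+c: b,c>0\}.
\]

\begin{proof}[Proof of Theorem \ref{thm:C}]
(1) The set $\Omega_d$ is open and convex, and its closure contains $z_n+c$ for every $c\geq-2$. The polynomial $z_n$ has $n$ distinct roots in $(-2,2)$. For $c>2$, the roots of $z_n+c$ are simple and at most one is real. Both properties persist under small perturbations, so each holds for some member of $\Omega_d$.

The polynomials with a triple root or with two distinct multiple roots form a set of codimension at least two. So we can join these two members by a path in $\Omega_d$ along which the number of real roots changes by at most two at a time. Every intermediate value of $r$ with the right parity then occurs.

(2) Apply Theorem \ref{thm:shift} to $\Gamma_{d,g}$. All sums below are over the edges of this graph. The set $\{\sum r_eQ_e:0\leq r_e\leq1\}$ contains finitely many integer polynomials. By Lemma \ref{lem:generate}, each of them is an integer combination of the $Q_e$. Let $N'$ be an integer that bounds the absolute values of the coefficients used, and take $N$ to be an integer.

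Let $F=(z-\tau)Q$ have integer coefficients, with $Q\in B$. Then
\[
P-F-(N+N')\sum Q_e=\tau Q+\Big(P-zQ-(N+N')\sum Q_e\Big).
\]
The term in parentheses has degree at most $n$ and is bounded for $Q\in B$. Since $B$ is a compact subset of the interior of $\mathcal K$, the right side lies in $\mathcal K$ for all $\tau\geq R$, if $R$ is large enough. So it equals $\sum r_eQ_e$ with real $r_e\geq0$.

The polynomial $\sum(r_e-\lfloor r_e\rfloor)Q_e$ has integer coefficients, so it is one of the finitely many considered above. It follows that
\[
P-F=\sum x_eQ_e\qquad\text{with integers } x_e\geq N.
\]
By Theorem \ref{thm:shift} and \eqref{eq:E}, the class $f_x$ is an orientable pseudo-Anosov class with the required characteristic polynomial. The roots of $Q$ are bounded. So, after increasing $R$, the spectral radius of $f_x$ on homology is the larger root of $s+s^{-1}=\tau$. It equals $\lambda(f_x)$ because $f_x$ is orientable.
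\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $K\subset\R$ have degree $d\leq g$. If $d=1$, take a double cover of the torus branched over $2g-2$ periodic points of a linear Anosov map. Some power of this map lifts to an orientable pseudo-Anosov class on $S_g$ with trace field $\Q$.

Now let $d\geq2$. Write $K\otimes\R=\R\times V$, where the first factor is the given embedding of $K$, and $V$ corresponds to the other $d-1$ embeddings. For $\xi\in V$, let $Q_\xi$ be the monic real polynomial whose roots are the values of these embeddings at $\xi$. By Theorem \ref{thm:C}(1), we have $Q_\xi\in\Omega_d$ for some $\xi$. Choose a compact neighborhood $B\subset\Omega_d$ of $Q_\xi$.

The ring of integers $\mathcal O_K$ is a lattice in $\R\times V$. A nontrivial character of the torus $(\R\times V)/\mathcal O_K$ has the form $v\mapsto\exp(2\pi i\operatorname{Tr}(av))$ with $0\neq a\in K$, so it is nontrivial on the line $\R\times\{0\}$. By Kronecker's theorem, every half-line in this direction is dense in the torus. Hence there are arbitrarily large $\tau\in\mathcal O_K$ whose component in $V$ is as close to $\xi$ as we like.

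The characteristic polynomial of such a $\tau$ over $\Q$ is $(z-\tau)Q$ with $Q\in B$. For large $\tau$, the root $\tau$ is simple, so $K=\Q(\tau)$. Theorem \ref{thm:C}(2) now gives an orientable pseudo-Anosov class on $S_g$ with trace field $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix $d$ with $2\leq d\leq g$. By Theorem \ref{thm:C}(1), there is a closed ball $B\subset\Omega_d$ of polynomials with $d-1$ distinct roots in $(-2,2)$.

Let $\lambda$ be a Salem number of degree $2d$, and let $\lambda_j^{\pm1}=e^{\pm2\pi i\theta_j}$, for $2\leq j\leq d$, be its conjugates on the unit circle. The numbers $1,\theta_2,\dots,\theta_d$ are linearly independent over $\Q$, by the following argument of Salem \cite{Sa}. Suppose that $\prod\lambda_j^{m_j}=1$ with $m_k\neq0$. A Galois automorphism taking $\lambda_k$ to $\lambda$ keeps the other $\lambda_j$ on the unit circle. This gives $\lambda^{m_k}=1$, which is false.

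By Kronecker's theorem, there are therefore infinitely many $k\geq1$ such that
\[
Q_k=\prod_{j=2}^d\big(z-2\cos 2\pi k\theta_j\big)\in B .
\]
The polynomial $(z-\lambda^k-\lambda^{-k})\,Q_k$ has integer coefficients. For large such $k$, Theorem \ref{thm:C}(2) shows that $\lambda^k$ is the stretch factor of an orientable pseudo-Anosov class on $S_g$.

For the density statement, note that only finitely many monic integer polynomials of degree less than $d$ have all their roots in $[-2,2]$. Shrink $B$ so that no member of $B$ shares a root with any of them. Then every integer polynomial $F=(z-\tau)Q$ with $Q\in B$ and $\tau>2$ is irreducible. So the larger root of $s+s^{-1}=\tau$ is a Salem number of degree $2d$.

Let $B'$ be a ball in the interior of $B$, and consider the integer polynomials
\[
F=z^d-aQ',\qquad a\in\mathbb N,\quad Q'\in B'.
\]
For large $a$, such an $F$ has the form $(z-\tau)Q$ with $Q\in B$ and $\tau-a$ bounded. For each large $a$ there are at least $ca^{d-1}$ of them, where $c>0$ is a constant. By Theorem \ref{thm:C}(2), for large $X$ at least $c'X^d$ Salem numbers of degree $2d$ below $X$ are stretch factors of orientable classes on $S_g$, for some $c'>0$.

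On the other hand, if $\lambda\leq X$ is a Salem number of degree $2d$, then the $d$ non-leading coefficients of the minimal polynomial of $\lambda+\lambda^{-1}$ are bounded by a constant multiple of $X$. So the number of all such Salem numbers is at most a constant multiple of $X^d$.
\end{proof}

\section{Generation of Polynomials}\label{sec:generation}

We now prove Lemma \ref{lem:generate}. Let $\Lambda$ be the group generated by the polynomials $Q_e$ of $\Gamma_d$. The polynomials $1,z_1,\dots,z_n$ form a basis of $\Z[z]_n$. The edges labeled $1$ and $1-t^n$ show that $1$ and $z_n$ lie in $\Lambda$. This settles the case $n=1$. For $n=2$, the edge labeled $1-t$ has $Q_e=z_1-2$, which settles that case.

Let $n\geq3$, and write $Q_J$ for the polynomial of an edge labeled $p_J$. Such an edge has $\eps_e=-1$. Expanding $p_J(t)p_J(t^{-1})$ gives
\begin{equation}\label{eq:QJ}
Q_\emptyset-Q_J=|J|+\sum_{j\in J}(z_j-z_{n-j})+\sum_{\substack{i,j\in J\\ i<j}}z_{j-i}.
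\end{equation}
By the choice of the word $w$, the sets $J$ that occur are
\[
\emptyset,\qquad \{j\}\ \ (j=1,\ j=2,\text{ or } j\text{ low}),\qquad
\{1,2\},\qquad \{1,k\}\ \ (k\text{ high}).
\]

The singletons show that $z_j-z_{n-j}\in\Lambda$ for $j=1$, for $j=2$, and for every $j<n/2$. This expression changes sign when $j$ is replaced by $n-j$, and it vanishes for $j=n/2$. Hence
\begin{equation}\label{eq:sym}
z_j-z_{n-j}\in\Lambda\qquad\text{for all }1\leq j\leq n-1.
\end{equation}

By \eqref{eq:QJ} and \eqref{eq:sym}, the set $\{1,2\}$ gives $z_1\in\Lambda$, and then $z_{n-1}\in\Lambda$. In the same way, the set $\{1,k\}$ gives $z_{k-1}\in\Lambda$ for every high letter $k$. This covers every $z_j$ with $j\geq2$ and $n/2\leq j\leq n-2$. The remaining $z_j$, those with $2\leq j<n/2$, follow from \eqref{eq:sym}. Therefore $\Lambda=\Z[z]_n$. \qed

\end{document}
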